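\documentclass[a4paper,10pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\sR}{\mathbb{R}}
\newcommand{\sZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\ex}{\mathfrak{e}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\mv}[1]{\mathbin{\triangleright_{#1}}}
\DeclareMathOperator{\cyl}{cyl}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
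\newtheorem{rk}[thm]{Remark}
\newtheorem{hypo}{Hypothesis}
\numberwithin{equation}{section}

\title{Differentiability of the flow constant and strict convexity of the Wulff crystal in three-dimensional first passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract:} We give the edges of $\sZ^d$ i.i.d.\ capacities, bounded away from $0$ and $\infty$. The flow constant $\nu(v)$ is the asymptotic capacity per unit area of a minimal cutset normal to $v$. For constant capacities it is a multiple of the $\ell^1$ norm, and its Wulff crystal is a cube. We prove that for $d=3$ and for every non-constant capacity law, $\nu$ is continuously differentiable away from the origin. Equivalently, the boundary of the Wulff crystal contains no segment. The main step holds in every dimension $d\geq3$: if $\nu$ is not differentiable at $v$, then the minimal cutsets normal to $v$ are localized, and there is a translation-covariant family of infinite minimal cutsets normal to $v$.

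\section{Introduction}
\subsection{First definitions and main results}
\subsubsection{The environment, the flow constant}
Let $d\geq3$ and let $(\ee_1,\dots,\ee_d)$ be the canonical basis of $\sR^d$. The edge of $\sZ^d$ from $x$ to $x+\ee_i$ is written $e=(x,i)$, and $x$ is called its base. For a function $f$ on the vertices we put $\nabla f(e)=\nabla_if(x)=f(x+\ee_i)-f(x)$. For a function $X$ on the edges we put $X_i(x)=X(e)$, and for $v\in\sR^d$ we put $v(e)=v_i$. The capacities $t=(t(e))_e$ are independent with common law $G$. The following assumption is in force in the whole paper.

\begin{hypo}\label{hypo}
The support of $G$ is a compact subset of $]0,+\infty[$. Its minimum is denoted by $m$ and its maximum by $M$.
\end{hypo}

\noindent{\bf Flow constant.} Let $v$ be a unit vector, $A$ a non-degenerate hyperrectangle normal to $v$ and centered at $0$, and $\cyl(A,h)=\{x+sv:x\in A,\,|s|\leq h\}$. The capacity of a set of edges is the sum of the capacities of its elements. Let $\tau(A,h)$ be the least capacity of a set of edges that separates, in $\cyl(A,h)$, the boundary vertices with $v\cdot x>0$ from those with $v\cdot x<0$. It is also the maximal flow between these two sets. By \cite{RT10,RT18}, there is a constant $\nu(v)$, independent of $A$ and $h>0$, such that
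\begin{equation}\label{eq:nu}
\lim_{n\to\infty}\frac{\tau(nA,nh)}{\cH^{d-1}(nA)}=\nu(v)\qquad\text{a.s.}
\end{equation}
The ratio is bounded, so its mean converges too. Extended by homogeneity, $\nu$ is a norm on $\sR^d$.

\noindent{\bf Wulff crystal.} This is the convex body
\[\cW=\{p\in\sR^d:\ p\cdot v\leq\nu(v)\text{ for all }v\in\sR^d\}\,.\]
The subdifferential of $\nu$ at $v\ne0$ is the face $\{p\in\cW:p\cdot v=\nu(v)\}$. We say that $v$ is a \emph{corner} of $\nu$ if this face has more than one point, that is, if $\nu$ is not differentiable at $v$.

\noindent{\bf Minimal cutsets in a cube.} Let $Q_n=\{0,\dots,n\}^d$ and let $\partial Q_n$ be the set of its vertices having a coordinate in $\{0,n\}$. Let $B_n$ be the set of edges whose base is in $\{0,\dots,n-1\}^d$. For $f:\partial Q_n\to\sR$ we set
\[F_n(f)=\min\Big\{\sum_{e\in B_n}t(e)|\nabla u(e)|:\ u:Q_n\to\sR,\ u=f\text{ on }\partial Q_n\Big\}\,.\]
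Let $u_n$ be a minimizer for $f(x)=v\cdot x$, selected measurably. By the coarea formula, for almost every $h$ the edge boundary of $\{u_n>h\}$ is a minimal cutset between the two parts of $\partial Q_n$ delimited by the hyperplane $\{v\cdot x=h\}$. Thus $u_n(x)-v\cdot x$ measures how far these cutsets stray from their hyperplanes.

\noindent{\bf Infinite minimal cutsets.} Let $U\subset\sZ^d$ be infinite with infinite complement. Its edge boundary is an infinite minimal cutset if no change of $U$ at finitely many vertices lowers its capacity. Such a set $U$ is a non-constant ground configuration of the Ising ferromagnet with couplings $t$.

\subsubsection{Main results}

\begin{thm}[Differentiability of the flow constant]\label{thm:main}
Let $d=3$. If $G$ satisfies hypothesis \ref{hypo} and is not a Dirac mass, then $\nu$ is of class $\mathcal C^1$ on $\sR^3\setminus\{0\}$. Equivalently, $\cW$ is strictly convex.
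\end{thm}

The law $G$ may have atoms and may be arbitrarily concentrated. For a Dirac mass, $\cW$ is the cube $[-m,m]^3$. So any amount of disorder destroys all the facets of the cube, and leaves no segment in their place. Theorem \ref{thm:main} is deduced from a description of corners that holds in all dimensions $d\geq3$.

\begin{thm}[Localization at a corner]\label{thm:loc}
Let $d\geq3$, let $G$ satisfy hypothesis \ref{hypo}, and let the unit vector $v$ be a corner of $\nu$.
\begin{itemize}
\item[(i)] There is a measurable real function $\ph_0$ of the environment with the following property. Put $u(x)=v\cdot x+\ph_0(t(\cdot+x))$. Almost surely, for every $h\in\sR$, the edge boundary of $\{u>h\}$ is an infinite minimal cutset.
\item[(ii)] The minimal cutsets in cubes are localized:
\[\lim_{R\to\infty}\limsup_{n\to\infty}\frac1{n^d}\sum_{x\in Q_n}\Prb\big(|u_n(x)-v\cdot x|\geq R\big)=0\,.\]
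\end{itemize}
\end{thm}

\begin{rk}
Hypothesis \ref{hypo} is stronger than the one of \cite{DT}, which allows null capacities; we do not treat that case. The proof gives no modulus of continuity for $\nabla\nu$. In view of \cite{BGP}, we expect theorem \ref{thm:main} to be false for $d\geq4$ and weak disorder.
\end{rk}

\subsection{Background}
Besides \eqref{eq:nu} we only use classical tools, among them the Efron--Stein inequality, Sion's minimax theorem and the following facts.

\begin{thm}[Theorem 6.7 in \cite{BLM}]\label{thm:BLM}
Let $Z$ be a bounded function of finitely many independent variables, and let $Z_k$ be its infimum over the $k$-th variable. If $\sum_k(Z-Z_k)^2\leq V$ almost surely, with $V$ constant, then $\Prb(Z>\E Z+s)\leq e^{-s^2/(2V)}$ for all $s>0$.
\end{thm}

\noindent{\bf Quantiles.} For $s\in]0,1[$ let $q_s(X)=\inf\{r:\Prb(X\leq r)\geq s\}$. We write $q_s(X|\cF)$ for the quantile of the conditional law. Quantiles are monotone in $X$ and commute with continuous non-decreasing maps. For bounded $X,Y$ and convex $H$ we have (see \cite[sections 1.2 and 2.2]{Vil})
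\begin{align}
\int_0^1H\big(q_s(Y)-q_s(X)\big)\,ds&\leq\E H(Y-X)\,,\label{eq:q1}\\
\int_0^1|q_s(Y)-q_s(X)|\,ds&=\sup\big\{\E f(Y)-\E f(X):\ f\text{ is $1$-Lipschitz}\big\}\,.\label{eq:q2}
\end{align}

\noindent{\bf Orthogonality.} For a set of edges $B$ and $X\in L^2$, let $\pi_BX=\E[X|t_B]-\E X$, where $t_B=(t(e))_{e\in B}$. If the sets $B^k$ are disjoint subsets of $B$, the $\pi_{B^k}$ are orthogonal projections on mutually orthogonal subspaces of the range of $\pi_B$. Hence
\begin{equation}\label{eq:orth}
\|\pi_BX\|_2^2-\sum_k\|\pi_{B^k}X\|_2^2=\Big\|\pi_BX-\sum_k\pi_{B^k}X\Big\|_2^2\geq0\,.
\end{equation}

\subsection{State of the art}
\subsubsection{Maximal flows}
The study of minimal cutsets in $\sZ^3$ goes back to Kesten \cite{Kes}. Cerf and Th\'eret \cite{CT} showed that the minimal cutsets in a domain converge to minimizers of the surface energy with tension $\nu$, and that the maximal streams converge to vector fields with values in $\cW$. Dembin and Th\'eret \cite{DT} obtained the large deviation principle for cutsets, in which $\nu$ is the local capacity of null cost. The macroscopic theory is therefore expressed through $\nu$, but it gives no information on the regularity of this norm.

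\subsubsection{Differentiability}
For $d=2$, cutsets are dual paths and $\nu$ is the time constant. Its differentiability was for decades a central question of first passage percolation. Auffinger and Damron \cite{AD} proved it at the edge of the percolation cone. In 2026, a manuscript of OpenAI \cite{OAI} proved it in all directions for Gamma weights, and Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} adapted that argument to planar last passage percolation with general weights. These proofs count coarse-grained paths and use the van den Berg--Kesten inequality. We have the same starting point as \cite{OAI}, the half-sum and the half-difference of two supporting functionals, but the rest of the argument is different. We know of no corresponding result for random cutsets in dimension $d\geq3$.

In periodic media the picture is opposite. Corners are related to gaps in the laminations by plane-like minimizers (Auer and Bangert \cite{AB}; Chambolle, Goldman and Novaga \cite{CGN}), and they are generic in rational directions (Feldman and Morfe \cite{FM}). Our use of divergence-free fields as calibrations comes from this literature, see in particular \cite{ChT,CGN}.

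\subsubsection{Localization of random interfaces}
Arguments of Imry--Ma type \cite{IM,HH} predict that disorder roughens two-dimensional interfaces. Bovier and K\"ulske \cite{BK} proved a form of this for a solid-on-solid model, with the method of Aizenman and Wehr \cite{AW}. Section \ref{sec:AW} adapts their argument. For $d\geq4$ and weak disorder, Bassan, Gilboa and Peled \cite{BGP} proved that the minimal cutsets normal to $\ee_d$ are localized.

Roughness does not by itself exclude a corner: the height of the interface could diverge slowly while a tilt keeps a linear cost. Moreover, when the face of $\cW$ is a segment, only the tilts in one direction have a linear cost. Theorem \ref{thm:loc} provides the missing link, for faces of any dimension.

\subsection{Sketch of the proof}
Suppose that $v$ is a corner. We encode a stack of cutsets as the level sets of $v\cdot x+\ph(x)$, with $\ph$ stationary. Its excess $\cE(\ph)$ is its capacity per unit volume minus $\nu(v)$.

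\noindent{\bf Step 1. Insensitivity to a slab.} The corner provides two maximal stationary streams with different means. Their half-difference $j$ has a non-zero mean, say in direction $\ee_1$, and almost does not cross the level sets. We resample the capacities outside a slab normal to $\ee_1$ and get a second field $\ph'$. The difference $\ph'-\ph$ is transported by $j$, so its law is almost constant across the slab. With \eqref{eq:orth}, this shows that the influence of the slab on $\ph(0)$ at least doubles, up to an error, when the slab is doubled. This influence is bounded. So, at precision $R$, the law of $\ph(0)$ is almost unaffected by conditioning on a slab much thinner than $R/\cE(\ph)$.

\noindent{\bf Step 2. Reduction of the amplitude.} By step 1, the centered conditional quantiles of $\ph$ given such slabs are much smaller than $\ph$, and we show that they can be glued at a moderate cost. We start from a field of range $L$ and typical size $L^{0.35}$. We divide repeatedly the length scale by a large constant $\lambda$, and the size by almost $\lambda^{3/8}$. As $3/8>0.35$, the size becomes bounded while the excess is still very small. The difficulty is that each step fails with a small probability, and the number of steps is unbounded. We show that a failure of large height must be preceded by a proportionally long run of unlikely events, which bounds the total damage.

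\noindent{\bf Step 3. No localization in dimension three.} If $\nu(v)>m\|v\|_1$, localization contradicts an Aizenman--Wehr bound. If $\nu(v)=m\|v\|_1$, we get a contradiction by raising the capacities on a sparse set that connects different flow lines of $j$.

\noindent{\bf Organization of the paper.} Section \ref{sec:prel} introduces the streams, the initial field and the conservation law. Steps 1 and 2 are carried out in sections \ref{sec:slab} and \ref{sec:red}. Theorem \ref{thm:loc} is proved in section \ref{sec:loc} and theorem \ref{thm:main} in section \ref{sec:three}.

\section{Preliminary work}\label{sec:prel}
We fix a unit vector $v$. The letters $c,C$ denote positive constants that may change from line to line. Until section \ref{sec:three} they depend only on $d$, $G$, $v$ and the streams $\sigma^\pm$ chosen in section \ref{sec:corner}.

\subsection{Stationary streams}
A random field is \emph{covariant} if it is a measurable function of $t$ that commutes with translations. A \emph{stream} is a covariant field $\sigma$ on the edges such that $|\sigma|\leq t$ and $\sum_i(\sigma_i(x)-\sigma_i(x-\ee_i))=0$ for all $x$. Its mean is the vector $\E\sigma=(\E\sigma_i(0))_i$. By summation by parts, $\sum_e\sigma(e)\nabla f(e)=0$ if $f$ has finite support, and
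\begin{equation}\label{eq:ibp}
\Big|\sum_{e\in B_n}\sigma(e)\nabla f(e)\Big|\leq C\sum_{x\in\partial Q_n}|f(x)|\qquad\text{for all }f:Q_n\to\sR\,.
\end{equation}
A random field $\ph:\sZ^d\to\sR$ is \emph{admissible} if it is bounded by a deterministic constant and the pair $(t,\ph)$ is stationary. It may depend on additional randomness. Its \emph{excess} is
\[\cE(\ph)=\sum_{i=1}^d\E\big[t_i(0)\,|v_i+\nabla_i\ph(0)|\big]-\nu(v)\,.\]
Since $t\geq m$, we have
\begin{equation}\label{eq:grad}
\E|\nabla\ph(e)|\leq C(1+|\cE(\ph)|)\,.
\end{equation}

\begin{lem}\label{lem:dual}
The set of means of streams is $\cW$. The excess of an admissible field is non-negative, and its infimum over bounded covariant fields is $0$.
\end{lem}
\begin{proof}
The covariant edge fields with $|\sigma|\leq t$ form a convex weak-$*$ compact subset of $(L^\infty)^d$, and the streams form a closed convex subset of it. So the set $K$ of means of streams is convex and compact. Consider $\sum_i\E[\sigma_i(0)(v_i+\nabla_i\ph(0))]$, with $|\sigma|\leq t$ covariant and $\ph$ bounded and covariant. Its infimum in $\ph$ is $v\cdot\E\sigma$ if $\sigma$ is a stream, and $-\infty$ otherwise. The minimax theorem gives
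\begin{equation}\label{eq:minimax}
\max_{p\in K}p\cdot v=\nu(v)+\inf_\ph\cE(\ph)\,.
\end{equation}

Let $D=\cyl(nA,n)\cap\sZ^d$ and $f_0=\ind_{\{v\cdot x>0\}}$. Remove a minimal cutset from $D$. Let $f$ be the indicator of the vertices of $D$ that remain connected to the upper boundary, and put $f=f_0$ outside $D$. Only $O(n^{d-2})$ edges not contained in $D$ have $\nabla f\neq\nabla f_0$. Hence, for any stream $\sigma$,
\[\tau(nA,n)\geq\sum_{e\subset D}\sigma(e)\nabla f(e)=\sum_{e\subset D}\sigma(e)\nabla f_0(e)+O(n^{d-2})\,.\]
The last sum has mean $(v\cdot\E\sigma+o(1))\cH^{d-1}(nA)$. So the left side of \eqref{eq:minimax} is at most $\nu(v)$.

Now let $\ph$ be admissible, $u=v\cdot x+\ph$ and $H>0$. For $|h|\leq H$ and $n$ large, the edge boundary of $\{u>h\}$ in $D$ becomes a cutset after adding $O(n^{d-2})$ edges. Its edges have their base in $\{|v\cdot x|\leq H+\|\ph\|_\infty+1\}$. Integrating in $h$, taking means and letting $n\to\infty$, we get $2H\nu(v)\leq(2H+2\|\ph\|_\infty+C)(\nu(v)+\cE(\ph))$. Letting $H\to\infty$ gives $\cE(\ph)\geq0$. Both sides of \eqref{eq:minimax} are therefore equal to $\nu(v)$. This holds for every $v$, so $K=\cW$.
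\end{proof}

\subsection{A field of finite range with small excess}
The iteration of section \ref{sec:red} needs a starting point. We obtain it by playing concentration against the number of coarse boundary conditions, in the spirit of \cite{Kes,Ale}.

\begin{prop}\label{prop:start}
For every $L\geq2$ there is a covariant field $\ph^L$ such that $|\ph^L|\leq CL$, $\cE(\ph^L)\leq CL^{-2/3}\log L$, and $\ph^L(0)$ depends only on the capacities of the edges with base in $]-L,L[^d$.
\end{prop}
\begin{proof}
{\bf Step 1. Construction.} The maps $F_L$ and $\bar F_L=\E F_L$ are seminorms. They vanish on constants and are at most $C\sum_{\partial Q_L}|f|$. Moreover
\begin{equation}\label{eq:coarea}
F_L(f)=\int_\sR F_L(\ind_{\{f>h\}})\,dh\,,
\end{equation}
by subadditivity in one direction and by the coarea formula for a minimizer in the other. When $f$ is an indicator, some minimizer is an indicator.

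Set $\ep_L=L^{-d}\bar F_L(v\cdot x)-\nu(v)$. The sets $y+B_L$, $y\in L\sZ^d$, partition the edges. Glue the minimizers with boundary values $v\cdot x$ in the cubes $y+Q_L$, and average the result over the $L^d$ translates of this grid. We get $v\cdot x+\ph^L$, where $\ph^L$ is covariant and has the stated range. A minimizer lies between the extreme boundary values, so $|\ph^L|\leq CL$. By convexity, $0\leq\cE(\ph^L)\leq\ep_L\leq C$. For any admissible $\ph$ we have $\ep_L\leq\cE(\ph)+C\|\ph\|_\infty/L$, so $\ep_L\to0$ by lemma \ref{lem:dual}. It is thus enough to prove
\begin{equation}\label{eq:rec}
\ep_L\leq\ep_{L^2}+CL^{-2/3}\log L
\end{equation}
and to sum this inequality along $L,L^2,L^4,\dots$

{\bf Step 2. Coarse boundary conditions.} Let $r=\lceil L^{1/3}\rceil$ and $\kappa=L^{-2/3}$. Partition $\sZ^d$ into cubes of side $r$, and call cells their non-empty intersections with $\partial Q_L$. Two cells are adjacent if they contain neighbouring vertices. This defines a connected graph of bounded degree with at most $C(L/r)^{d-1}$ vertices. For a union of cells $A$, let $k(A)$ be the number of adjacent pairs with exactly one cell in $A$. These pairs determine $A$ up to complement, so at most $L^{Ck}$ sets have $k(A)=k\geq1$.

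We always have $F_L(\ind_A)\leq(M/m)\bar F_L(\ind_A)$, so a minimal cutset has at most $C\bar F_L(\ind_A)$ edges. Raising one capacity increases $F_L(\ind_A)$ by at most $M$, and not at all if the edge is outside this cutset. Theorem \ref{thm:BLM} therefore applies to $-F_L(\ind_A)$ with $V=C\bar F_L(\ind_A)$. By a union bound, outside an event of probability at most $L^{-d-1}$, we have for all $A$
\[\bar F_L(\ind_A)-F_L(\ind_A)\leq C\big(\bar F_L(\ind_A)k(A)\log L\big)^{1/2}\leq\kappa\bar F_L(\ind_A)+C\kappa^{-1}k(A)\log L\,.\]
By \eqref{eq:coarea}, outside the same event, every $f$ that is constant on cells satisfies
\begin{equation}\label{eq:coarse}
(1-\kappa)\bar F_L(f)\leq F_L(f)+C\kappa^{-1}\log L\sum_{A,A'\text{ adjacent cells}}|f(A)-f(A')|\,.
\end{equation}

{\bf Step 3. Conclusion.} Let $u=v\cdot x+\ph^{L^2}$. On each cell, let $f$ be the value of $u$ at a fixed vertex of the cell. By \eqref{eq:grad}, $\E\sum_{\partial Q_L}|u-f|\leq CrL^{d-1}$. For the same reason the sum in \eqref{eq:coarse} has mean at most $Cr(L/r)^{d-1}\leq CL^{d-1}/r$, as $d\geq3$. On the exceptional event we use $\bar F_L(f)\leq CL^{d+1}$. Since $\E u-v\cdot x$ is constant, Jensen's inequality gives $\bar F_L(v\cdot x)\leq\E[\bar F_L(u)]$. Therefore
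\[(1-\kappa)\bar F_L(v\cdot x)\leq\E[F_L(u)]+CrL^{d-1}+C(\kappa r)^{-1}L^{d-1}\log L\,.\]
As $\E[F_L(u)]\leq L^d(\nu(v)+\ep_{L^2})$, this yields \eqref{eq:rec}.
\end{proof}

\subsection{The conservation law given by a corner}\label{sec:corner}
\emph{From now on, $v$ is a corner.} By lemma \ref{lem:dual} there are streams $\sigma^+,\sigma^-$ with different means such that $v\cdot\E\sigma^\pm=\nu(v)$. We fix any such pair and put
\[\sigma=\tfrac12(\sigma^++\sigma^-)\,,\qquad j=\tfrac12(\sigma^+-\sigma^-)\,.\]
These are streams, and $|\sigma|+|j|\leq t$. After permuting the coordinates, $w:=\E j_1(0)\neq0$. For any function $\ph$ on the vertices, we define a function on the edges by
\begin{equation}\label{eq:ex}
\ex(\ph)=t\,|v+\nabla\ph|-\sigma\,(v+\nabla\ph)\ \geq\ |j|\,|v+\nabla\ph|\,.
\end{equation}
If $\ph$ is admissible, then $\cE(\ph)=\sum_i\E[\ex(\ph)_i(0)]$, by stationarity and the node law.

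\noindent{\bf Truncated moves.} Let $g_T(s)=\max(-T,\min(s,T))$ and
\[z\mv T\ph=z+g_T(\ph-z)\,.\]
This is $z$ moved towards $\ph$ by at most $T$. On each edge, $\nabla g_T(\ph-z)=\chi\nabla(\ph-z)$, where $\chi\in[0,1]$ is the fraction of the edge on which the linear interpolation of $\ph-z$ lies in $]-T,T[$. Thus $\nabla(z\mv T\ph)=(1-\chi)\nabla z+\chi\nabla\ph$, and
\begin{equation}\label{eq:chain}
\max\big(\ex(z\mv T\ph),\ |j|\,|\nabla g_T(\ph-z)|\big)\leq\ex(z)+\chi\,\ex(\ph)\,.
\end{equation}

\noindent{\bf Slabs.} An interval is a set $I=[a,b]$ with integers $a<b$, and $|I|=b-a$. Its slab is the set of edges whose base satisfies $a\leq x_1<b$. Let $\cF_I$ be the $\sigma$-field generated by their capacities. A family of fields is \emph{transversally stationary} if its law is invariant under the translations by $\ee_2,\dots,\ee_d$. For a random function $X$ on the edges we put
\[\langle X\rangle_I=\sum_{k=a}^{b-1}\sum_{i=1}^d\E[X_i(k\ee_1)]\,.\]
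Finally, let $\omega(r)$ be the larger of the two values of $\E\big|r^{-1}\sum_{k=0}^{r-1}s_1(k\ee_2)-\E s_1(0)\big|$ for $s\in\{\sigma,j\}$, and let
\[\delta(R)=\frac1R+\inf_{r\geq1}\Big(\omega(r)+\frac{2Mr}R\Big)\,.\]
By the ergodic theorem $\omega(r)\to0$. Hence $\delta(R)$ decreases to $0$ as $R\to\infty$.

\begin{lem}\label{lem:flux}
Let $f$ be a random field such that $(t,f)$ is transversally stationary, $|f|\leq A$ and $\E|\nabla_2f(x)|\leq A/R$ for all $x$. For $s\in\{\sigma,j\}$ and $I=[a,b]$,
\begin{equation}\label{eq:flux}
\big|\langle s\nabla f\rangle_I-\E[s_1(0)]\,\big(\E f(b\ee_1)-\E f(a\ee_1)\big)\big|\leq2A\delta(R)\,.
\end{equation}
Consequently, for all integers $k,k'\in I$,
\begin{equation}\label{eq:cons}
|w|\,\big|\E f(k\ee_1)-\E f(k'\ee_1)\big|\leq\langle|j|\,|\nabla f|\rangle_I+2A\delta(R)\,.
\end{equation}
\end{lem}
\begin{proof}
Transversal stationarity and the node law give
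\[\sum_i\E[s_i(x)\nabla_if(x)]=\E[s_1(x)f(x+\ee_1)]-\E[s_1(x-\ee_1)f(x)]\,.\]
So $\langle s\nabla f\rangle_I=\E[s_1((b-1)\ee_1)f(b\ee_1)]-\E[s_1((a-1)\ee_1)f(a\ee_1)]$. The covariance of $s_1(x)$ and $f(y)$ is unchanged when $x$ and $y$ are both translated by $k\ee_2$. Average over $0\leq k<r$ and then replace $f(y+k\ee_2)$ by $f(y)$. This gives $|\Cov(s_1(x),f(y))|\leq A\omega(r)+2MrA/R$, and \eqref{eq:flux} follows. For \eqref{eq:cons}, take $s=j$ on the interval between $k$ and $k'$.
\end{proof}

\section{Insensitivity to the capacities of a slab}\label{sec:slab}
We now carry out step 1 of the sketch. Let $\theta=2^{-p}$ with $p\geq1$ an integer. We consider an admissible field $\ph$, a number $R>0$ and an integer $\ell\geq1$ such that
\begin{equation}\label{eq:H1}
\cE(\ph)\leq\min(1,\theta R/\ell)\qquad\text{and}\qquad\delta(R)\leq\theta\,.
\end{equation}
This condition remains true when $R$ is increased.

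\begin{prop}\label{prop:slab}
Assume \eqref{eq:H1} and $\Prb(|\ph(0)|>R)\leq1/20$. Then
\begin{equation}\label{eq:max}
\Prb\Big(\max_{I\ni0,\,|I|\leq\ell}\Prb\big(|\ph(0)|>2R\,\big|\,\cF_I\big)>\frac1{10}\Big)\leq Cp\theta\,,
\end{equation}
and for every interval $I\ni0$ of length $\ell$,
\begin{equation}\label{eq:quant}
\E\int_{1/3}^{2/3}\min\big(|q_s(\ph(0)|\cF_I)-q_s(\ph(0))|,R\big)\,ds\leq C\theta^{2/5}R\,.
\end{equation}
\end{prop}

\subsection{Resampling outside a slab}
Let $z$ be an admissible field, possibly $\ph$ itself. Given $(t,z)$, draw $(t',\ph')$ according to the conditional law of $(t,\ph)$ given $\cF_I$. We call $\ph'$ an \emph{$I$-replica} of $\ph$, and we write $\E'$ for the expectation given $(t,z)$. The pair $(t',\ph')$ has the law of $(t,\ph)$, we have $t'=t$ on the slab, and $(t,z,t',\ph')$ is transversally stationary.

\begin{lem}\label{lem:replica}
Let $\ph,z$ be admissible with excess at most $1$, and let $\ph'$ be an $I$-replica of $\ph$. For all $T>0$, both $\langle\ex(z\mv T\ph')\rangle_I$ and $\langle|j|\,|\nabla g_T(\ph'-z)|\rangle_I$ are at most
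\[2|I|\,(\cE(\ph)+\cE(z))+CT\delta(T)\,.\]
\end{lem}
\begin{proof}
Let $\sigma'$ and $\ex'$ be defined as $\sigma$ and $\ex$, in the environment $t'$. On the slab $t'=t$, so
\[(\sigma'-\sigma)\nabla(\ph'-z)=\ex(\ph')-\ex'(\ph')+\ex'(z)-\ex(z)\,.\]
Put $f=g_T(\ph'-z)$ and multiply by the corresponding factor $\chi$. As $\ex$ and $\ex'$ are non-negative,
\[\chi\,\ex(\ph')\leq(\sigma'-\sigma)\nabla f+\ex'(\ph')+\ex(z)\,.\]
We have $|f|\leq T$, and $\E|\nabla_2f|\leq C$ by \eqref{eq:grad}. Apply \eqref{eq:flux} to $(t,f)$ and to $(t',f)$, with $A=CT$ and $R=T$. The main terms are equal, so $\langle(\sigma'-\sigma)\nabla f\rangle_I\leq CT\delta(T)$. Hence $\langle\chi\,\ex(\ph')\rangle_I\leq|I|(\cE(\ph)+\cE(z))+CT\delta(T)$, and \eqref{eq:chain} concludes the proof.
\end{proof}

Let $\rho_I$ be the conditional law of $\ph(0)$ given $\cF_I$, minus the law of $\ph(0)$. We measure this signed measure at precision $R$ by
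\[\|\rho_I\|_R^2=\iint e^{-|s-s'|/R}\rho_I(ds)\rho_I(ds')=\int_\sR\Big|\int e^{\mathrm i\xi s/R}\rho_I(ds)\Big|^2\frac{d\xi}{\pi(1+\xi^2)}\,.\]
By Fourier inversion and the Cauchy--Schwarz inequality, for $h$ Lipschitz with compact support,
\begin{equation}\label{eq:sob}
\Big|\int h(s/R)\,\rho_I(ds)\Big|\leq C\big(\|h\|_{L^2}+\|h'\|_{L^2}\big)\|\rho_I\|_R\,.
\end{equation}

\begin{lem}\label{lem:kernel}
Assume \eqref{eq:H1}. For $0\leq i\leq p$ and every interval $J\ni0$ of length $2^i\ell$, we have $\E\|\rho_J\|_R^2\leq Cp2^i\theta$.
\end{lem}
\begin{proof}
Take $z=\ph$, a $J$-replica $\ph'$, and $\psi=\ph'-\ph$. We have $|\nabla e^{-|\psi|/R}|\leq R^{-1}\sum_{k\geq1}e^{1-k}|\nabla g_{kR}(\psi)|$. By lemma \ref{lem:replica} and \eqref{eq:H1},
\begin{equation}\label{eq:expflux}
\big\langle|j|\,|\nabla e^{-|\psi|/R}|\big\rangle_J\leq C2^i\theta\,.
\end{equation}
Given $\cF_J$, the variables $\ph(x)$ and $\ph'(x)$ are independent with the same law. By stationarity, $\E e^{-|\psi(k\ee_1)|/R}$ is therefore equal to $\E\|\rho_{J-k}\|_R^2$ plus a non-negative constant that depends neither on $J$ nor on $k$. Let $\mu_i\leq1$ be the maximum of $\E\|\rho_J\|_R^2$ over the intervals $J\ni0$ of length $2^i\ell$. By \eqref{eq:cons}, \eqref{eq:grad} and \eqref{eq:expflux}, \emph{every} such interval satisfies $\E\|\rho_J\|_R^2\geq\mu_i-C2^i\theta$.

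The slabs of $[-2^i\ell,0]$ and $[0,2^i\ell]$ are disjoint. Apply \eqref{eq:orth} to $e^{\mathrm i\xi\ph(0)/R}$ and integrate in $\xi$. We obtain $\mu_{i+1}\geq2\mu_i-C2^i\theta$. Hence $2^{-i}\mu_i\leq2^{-p}\mu_p+Cp\theta\leq Cp\theta$.
\end{proof}

\subsection{Proof of proposition \ref{prop:slab}}
{\bf Step 1. The maximal inequality.} Fix a Lipschitz function $h$ with $\ind_{[-1,1]}\leq h\leq\ind_{[-2,2]}$. For an interval $J$, let
\[X_J=\int h(s/R)\rho_J(ds)\qquad\text{and}\qquad\mathcal G_J=\big\{\Prb(|\ph(0)|>2R\,|\,\cF_J)\leq1/10\big\}\,.\]
Since $\E h(\ph(0)/R)\geq19/20$, we have $|X_J|\geq1/20$ outside $\mathcal G_J$. By \eqref{eq:sob} and lemma \ref{lem:kernel},
\begin{equation}\label{eq:GJ}
\Prb(\mathcal G_J^c)\leq400\,\E X_J^2\leq Cp2^i\theta\qquad\text{if }J\ni0,\ |J|=2^i\ell,\ 0\leq i\leq p\,.
\end{equation}
For $0\leq a,b\leq\ell$, independence gives $X_{[-a,b]}=\E\big[\E[X_{[-\ell,\ell]}|\cF_{[-\ell,b]}]\,\big|\,\cF_{[-a,\ell]}\big]$. Two applications of Doob's $L^2$ inequality give $\E\max_{a,b}X_{[-a,b]}^2\leq16\,\E X_{[-\ell,\ell]}^2\leq Cp\theta$. This proves \eqref{eq:max}.

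{\bf Step 2. The sign of the large values.} The norm $\|\cdot\|_R$ does not tell whether the large values of $\ph(0)$ are positive or negative, although this affects the quantiles. We need a second conserved quantity. Put
\[T=2^pR\,,\qquad\kappa=\frac{\E g_T(\ph(0))}T\,,\qquad Y_J=\frac1T\int g_T\,d\rho_J\,.\]
Let $H:[0,1]\to[0,1]$ be Lipschitz, equal to $0$ on $[0,1/2]$ and to $1$ on $[2/3,1]$. With $J$ and $\psi$ as in the proof of lemma \ref{lem:kernel}, define
\[f(x)=H\big(\E'e^{-|\psi(x)|/(100R)}\big)\Big(\frac{\E'g_T(\psi(x))}T-\kappa\Big)^2\,.\]
Then $0\leq f\leq4$ and $|\nabla f|\leq C\E'|\nabla e^{-|\psi|/(100R)}|+CT^{-1}\E'|\nabla g_T(\psi)|$. So $\E|\nabla_2f|\leq C/R$. By \eqref{eq:expflux} at precision $100R$ and by lemma \ref{lem:replica}, $\langle|j|\,|\nabla f|\rangle_J\leq C2^i\theta$. By \eqref{eq:cons} and stationarity, the values of $\E f(0)$ for two intervals $J\ni0$ of length $2^i\ell$ differ by at most $C2^i\theta$.

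On $\mathcal G_J$, the first factor of $f(0)$ equals $1$ if $|\ph(0)|\leq2R$, because $0.9e^{-0.04}>2/3$. It equals $0$ if $|\ph(0)|\geq200R$, because $0.1+e^{-1.98}<1/2$. When $|\ph(0)|\leq200R$, the second factor differs from $Y_J^2$ by at most $C\theta$. Since $Y_J$ is $\cF_J$-measurable, \eqref{eq:GJ} gives
\[0.9\,\E Y_J^2-Cp2^i\theta\leq\E f(0)\leq\E Y_J^2+Cp2^i\theta\,.\]
Let $y_i\leq1$ be the maximum of $\E Y_J^2$ over the intervals $J\ni0$ of length $2^i\ell$. We have shown that each of them satisfies $\E Y_J^2\geq0.9\,y_i-Cp2^i\theta$. By \eqref{eq:orth}, $y_{i+1}\geq1.8\,y_i-Cp2^i\theta$. Hence
\[y_0\leq1.8^{-p}+Cp\theta\sum_{i<p}(2/1.8)^i\leq Cp\,1.8^{-p}\leq C\theta^{4/5}\,,\]
since $1.8>2^{4/5}$. Next, $g_R(s)/R-g_T(s)/T=\sum_{i<p}h_0(s/(2^iR))$, where $h_0=g_1-g_2/2$ is Lipschitz with compact support. We apply \eqref{eq:sob} and lemma \ref{lem:kernel} at each precision $2^iR$. For $I\ni0$ of length $\ell$ we get
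\begin{equation}\label{eq:ramp}
\E\Big|\frac1R\int g_R\,d\rho_I\Big|\leq C\theta^{2/5}+Cp\sqrt{p\theta}\leq C\theta^{2/5}\,.
\end{equation}

{\bf Step 3. Quantiles.} A $1$-Lipschitz function that is constant on $]-\infty,-2]$ and on $[2,\infty[$ can be written $\alpha+\alpha'g_1+h$, with $|\alpha'|\leq2$ and $h$ a $3$-Lipschitz function supported in $[-2,2]$. By \eqref{eq:q2} and \eqref{eq:sob},
\[\int_0^1\big|g_{2R}\big(q_s(\ph(0)|\cF_I)\big)-g_{2R}\big(q_s(\ph(0))\big)\big|\,ds\leq CR\|\rho_I\|_R+2\Big|\int g_R\,d\rho_I\Big|\,.\]
For $s\in[1/3,2/3]$ we have $|q_s(\ph(0))|\leq R$, so this integrand dominates the one in \eqref{eq:quant}. Lemma \ref{lem:kernel} and \eqref{eq:ramp} give \eqref{eq:quant}.\qed

\section{Reduction of the amplitude}\label{sec:red}
Step 2 of the sketch is the following statement.

\begin{prop}\label{prop:red}
There is $R_*<\infty$ such that, for every $\ep>0$, some admissible field $\ph$ satisfies $\cE(\ph)\leq\ep$ and $\Prb(|\ph(0)|>R_*)\leq1/20$.
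\end{prop}

\subsection{Quantile fields}
Let $(\ph,R,\ell,\theta)$ satisfy the assumptions of proposition \ref{prop:slab}. Let $\zeta$ be uniform on $\{0,\dots,\ell-1\}$ and $S$ uniform on $[1/3,2/3]$, with $t,\zeta,S$ independent. For $x\in\sZ^d$, let $I(x)=[a,a+\ell]$, where $a\in\zeta+\ell\sZ$ and $a\leq x_1<a+\ell$. The \emph{quantile field} of $\ph$ at length $\ell$ is
\[\Psi(x)=q_S(\ph(x)|\cF_{I(x)})-q_S(\ph(0))\,.\]
It is a function of $(t,\zeta,S)$ only. It is admissible, and $\|\Psi\|_\infty\leq2\|\ph\|_\infty$. By \eqref{eq:quant},
\begin{equation}\label{eq:Psi}
\E\big[\min(|\Psi(x)|,T)\,\big|\,\zeta\big]\leq C\theta^{2/5}T\qquad\text{for all $x$ and all }T\geq R\,.
\end{equation}
Rare large values may give $\Psi$ a large excess. But truncated moves towards $\Psi$ are cheap.

\begin{lem}\label{lem:link}
Let $z$ be admissible with $\cE(z)\leq1$, and let $(t,z)$ be independent of $(\zeta,S)$. For all $T\geq R$, the field $z\mv T\Psi$ is admissible and
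\[\cE(z\mv T\Psi)\leq C\cE(z)+C\theta^{2/5}\,T/\ell\,.\]
\end{lem}
\begin{proof}
The triple $(t,z,\Psi)$ is stationary, which gives admissibility. Condition on $\zeta$ and let $I=I(0)=[a,b]$. The conditional law is invariant under translation by $\ell\ee_1$, so it is enough to bound $\ell^{-1}\langle\ex(z\mv T\Psi)\rangle_I$.

For $s\in]0,1[$ put $\ph_s(x)=q_s(\ph(x)|\cF_I)$ and $z_s=z\mv{2T}\ph_s$. Let $\ph'$ be an $I$-replica of $\ph$. At each vertex, $z\mv{2T}\ph'$ is a continuous non-decreasing function of $\ph'$. Its quantile of order $s$ given $(t,z)$ is thus $z_s$. On each edge, $\ex$ is a convex function of the gradient. By \eqref{eq:q1}, lemma \ref{lem:replica} and \eqref{eq:H1},
\begin{equation}\label{eq:rearr}
\int_0^1\langle\ex(z_s)\rangle_I\,ds\leq\langle\ex(z\mv{2T}\ph')\rangle_I\leq2\ell\,\cE(z)+C\theta T\,.
\end{equation}
For $s\in[1/3,2/3]$, the constant $q=q_s(\ph(0))$ satisfies $|q|\leq T$. Hence $z\mv T(\ph_s-q)=z\mv T(z_s-q)$. By \eqref{eq:chain}, $\ex(z\mv T\Psi)\leq\ex(z)+\ex(z_S)$ on the edges with both endpoints in $\{a\leq x_1<b\}$. As $\ex\geq0$ and $S$ has density at most $3$, these edges contribute at most $7\ell\,\cE(z)+C\theta T$ by \eqref{eq:rearr}.

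One edge remains in $\langle\cdot\rangle_I$, namely $((b-1)\ee_1,1)$. There we use
\[\ex(z\mv T\Psi)\leq2M\big(1+2|\nabla z|+\min(|\nabla\Psi|,2T)\big)\,.\]
By \eqref{eq:grad} and \eqref{eq:Psi}, the mean of this quantity is at most $C+C\theta^{2/5}T$. Finally $1\leq R\delta(R)\leq\theta T$.
\end{proof}

\subsection{Proof of proposition \ref{prop:red}}
Let $\lambda=2^p$ be large, $\theta=1/\lambda$ and $\beta=3/8$. Choose $R_*$ with $\delta(R_*)\leq\theta$. Let $N$ be large, and put
\[L=\lambda^N,\qquad\ell_k=\lambda^{N-k},\qquad K=\lfloor0.96N\rfloor\,.\]

{\bf Step 1. The initial field.} Let $c_0=L^{0.35}$. The variable $\ph^L(0)$ of proposition \ref{prop:start} is $\cF_{[-L,L]}$-measurable, and $2L\,\cE(\ph^L)/c_0\to0$ as $N\to\infty$. Lemma \ref{lem:kernel}, applied with $R=c_0$, $\ell=2L$ and arbitrarily large values of its parameter $p$, shows that
\[1-\E e^{-|X-X'|/c_0}=\E\|\rho_{[-L,L]}\|_{c_0}^2\longrightarrow0\,,\]
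where $X,X'$ are independent copies of $\ph^L(0)$. So, by subtracting a suitable constant from $\ph^L$, we get an admissible field $\Psi_0$ such that, for $N$ large,
\begin{equation}\label{eq:init}
|\Psi_0|\leq CL\,,\qquad\cE(\Psi_0)\leq c_0/L\,,\qquad\Prb(|\Psi_0(0)|>c_0)=o(1)\quad\text{as }N\to\infty\,.
\end{equation}

{\bf Step 2. The iteration.} Let $U_1,U_2,\dots$ be uniform on $[1,2]$, independent of each other and of everything else. Suppose that $\Psi_0,\dots,\Psi_k$ have been built. Put
\[W_k=\max_{0\leq i\leq k}\lambda^{\beta i}|\Psi_i(0)|\,.\]
If $k\geq1$, let $c_k$ be the smallest number $c\geq7c_{k-1}$ such that $\Prb(W_k>c)\leq1/20$. Let $R_k=c_k\lambda^{-\beta k}$. We visit the fields $\Psi_i$ in turn, with shorter and shorter moves:
\[z_0^k=\Psi_0\,,\qquad z_i^k=z_{i-1}^k\mv{U_iT_i^k}\Psi_i\,,\quad T_i^k=2c_k\lambda^{-\beta(i-1)}\quad(1\leq i\leq k)\,,\qquad\ph_k=z_k^k\,.\]
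The whole chain is rebuilt for each $k$. If $R_k<R_*$ or $k=K$, we stop. Otherwise $\Psi_{k+1}$ is the quantile field of $\ph_k$ at length $\ell_{k+1}$, built with new independent variables $(\zeta,S)$.

We prove by induction that for every $k$ reached by the construction,
\begin{equation}\label{eq:ind}
\Prb(|\ph_k(0)|>R_k)\leq\frac1{20}\,,\qquad c_k\leq L^{0.355}\,,\qquad\cE(\ph_k)\leq\frac{R_k}{\ell_k}\leq L^{-0.045}\,.
\end{equation}
Fix such a $k$ and assume \eqref{eq:ind} for all $l<k$. As $R_l\geq R_*$ and $R_l/\ell_l=\theta R_l/\ell_{l+1}$, the assumptions of proposition \ref{prop:slab} hold for $(\ph_l,R_l,\ell_{l+1},\theta)$, for all $l<k$.

{\bf Step 3. Comparison of $\ph_l(0)$ with $W_l$.} Let $i\leq l\leq k$. The moves after the $i$-th have total length at most $\sum_{i'>i}2T_{i'}^l$, so
\begin{equation}\label{eq:tail}
|\ph_l(0)-z_i^l(0)|\leq5c_l\lambda^{-\beta i}\,.
\end{equation}
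If $W_i\leq c_l$, then $|\Psi_{i'}(0)-\Psi_{i'-1}(0)|\leq T^l_{i'}$ for $1\leq i'\leq i$, hence $z_i^l(0)=\Psi_i(0)$. With $i=l=k$, this gives the first claim in \eqref{eq:ind}. In general it gives
\begin{equation}\label{eq:imp}
W_i\leq c_l\quad\Longrightarrow\quad|\ph_l(0)|\leq6c_l\lambda^{-\beta i}\,.
\end{equation}

Conversely, fix $t$ and the fields $\Psi_i$, and suppose that $W_l>7c_l$. Pick $i\leq l$ with $|\Psi_i(0)|>7c_l\lambda^{-\beta i}$. If $i=0$, then $z_i^l(0)=\Psi_i(0)$. If $i\geq1$, then $z_i^l(0)$ is either $\Psi_i(0)$ or $z^l_{i-1}(0)\pm U_iT_i^l$, where neither the sign nor $z^l_{i-1}(0)$ depends on $U_i$. So the probability that $|z_i^l(0)|\leq7c_l\lambda^{-\beta i}$ is at most $7\lambda^{-\beta}\leq1/2$. When this does not happen, \eqref{eq:tail} gives $|\ph_l(0)|>2R_l$. Therefore, for every interval $I$,
\begin{equation}\label{eq:detect}
\Prb(W_l>7c_l\,|\,\cF_I)\leq2\,\Prb(|\ph_l(0)|>2R_l\,|\,\cF_I)\,.
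\end{equation}

{\bf Step 4. A high value requires a long run of unlikely events.} For $l<k$ define
\[\Lambda_l=\Big\{\max_{I\ni0,\,|I|\leq\ell_{l+1}}\Prb\big(|\ph_l(0)|>2R_l\,\big|\,\cF_I\big)>\frac1{10}\Big\}\cup\Big\{|\Psi_{l+1}(0)|>\lambda^{-\beta}R_l\Big\}\,.\]
By \eqref{eq:max} and \eqref{eq:Psi}, $\Prb(\Lambda_l)\leq Cp\theta+C\lambda^{\beta-2/5}\leq\gamma$, where $\gamma:=C\lambda^{-1/40}$. We claim that
\begin{equation}\label{eq:key}
|\Psi_{l+1}(0)|\leq7c_l\lambda^{-\beta i}\qquad\text{outside $\Lambda_i$, for all }i<l<k\,.
\end{equation}
Indeed, let $I\ni0$ have length $\ell_{l+1}\leq\ell_{i+1}$. We use \eqref{eq:imp}, then $c_l\geq7c_i$, then \eqref{eq:detect} for the index $i$. Outside $\Lambda_i$ we get
\[\Prb\big(|\ph_l(0)|>6c_l\lambda^{-\beta i}\,\big|\,\cF_I\big)\leq\Prb(W_i>7c_i\,|\,\cF_I)\leq\frac15\,.\]
The conditional quantiles of $\ph_l(0)$ of order in $[1/3,2/3]$ are then at most $6c_l\lambda^{-\beta i}$ in absolute value. The unconditional ones are at most $R_l\leq c_l\lambda^{-\beta i}$. This proves \eqref{eq:key}.

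{\bf Step 5. The bound on $c_k$.} Let $X_l=\log_\lambda W_l$ and $y_l=\log_\lambda c_l$. Both sequences are non-decreasing, and $(y_l)$ is deterministic. Each $z_i^l$ lies between $z^l_{i-1}$ and $\Psi_i$, so $\|\Psi_{l+1}\|_\infty\leq2\max_{i\leq l}\|\Psi_i\|_\infty$. With \eqref{eq:init}, this gives $X_k\leq2N$. For $l<k$ set
\[J_l=\max(X_{l+1},y_l)-\max(X_l,y_l)\,.\]
This expression can only increase if $y_l$ is replaced by a smaller number. We claim that
\begin{equation}\label{eq:path}
\sum_{l<k}J_l\leq2N\,\ind_{\Lambda_0}+\sum_{l<k}\ind_{\Lambda_l}\,(y_{l+1}-y_l+1)\,.
\end{equation}
Replacing each $y_l$ by $y_0$ shows that the left side is at most $2N$, so we may assume that $\Lambda_0$ does not occur. If $\Lambda_l$ does not occur, then $\lambda^{\beta(l+1)}|\Psi_{l+1}(0)|\leq c_l$ and $J_l=0$. Let $\{i+1,\dots,l\}$ be a maximal run of indices smaller than $k$ whose events occur. Then $\Lambda_i$ does not occur. We apply \eqref{eq:key} to each index of the run. As $\beta(l+1-i)+\log_\lambda7\leq l-i$ for $\lambda\geq7^4$, we get $X_{l+1}\leq\max(X_{i+1},y_l+l-i)$. Hence
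\[\sum_{l'=i+1}^lJ_{l'}\leq\max(X_{l+1},y_{i+1})-\max(X_{i+1},y_{i+1})\leq y_l-y_{i+1}+l-i\,.\]
Summing over the runs proves \eqref{eq:path}.

On the other hand, the definition of $c_{l+1}$ gives $\Prb(X_{l+1}>y)>1/20$ for $y_l+\log_\lambda7\leq y<y_{l+1}$. So
\[\E(X_l-y_l)_++\E J_l=\E(X_{l+1}-y_l)_+\geq\E(X_{l+1}-y_{l+1})_++\frac{y_{l+1}-y_l-\log_\lambda7}{20}\,.\]
We sum over $l<k$ and use \eqref{eq:path}. Since $\E(X_0-y_0)_+\leq2N\,\Prb(|\Psi_0(0)|>c_0)$, we obtain
\begin{equation}\label{eq:yk}
\Big(\frac1{20}-\gamma\Big)(y_k-y_0)\leq N\Big(3\gamma+\log_\lambda7+2\,\Prb(|\Psi_0(0)|>c_0)\Big)\,.
\end{equation}
For $\lambda$ large and then $N$ large, this gives $y_k-y_0\leq0.005N$. This is the second claim in \eqref{eq:ind}.

{\bf Step 6. The excess.} For $i\leq k$ put $E_i=c_k\lambda^{-\beta i}/\ell_i$. This sequence increases, and
\[E_k=\frac{R_k}{\ell_k}\leq\lambda^{0.355N-N+(5/8)\,0.96N}=L^{-0.045}\,.\]
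We show by induction on $i$ that $\cE(z_i^k)\leq E_i$. For $i=0$ this follows from \eqref{eq:init}. For $i\geq1$, the pair $(t,z_{i-1}^k)$ is independent of $U_i$ and of the variables $(\zeta,S)$ used for $\Psi_i$. Also $T_i^k\geq R_{i-1}$ and $T_i^k/\ell_i=2\lambda^\beta E_i$. Lemma \ref{lem:link}, applied given $U_i$, yields
\begin{equation}\label{eq:Ei}
\cE(z_i^k)\leq CE_{i-1}+C\theta^{2/5}\lambda^\beta E_i=C\big(\lambda^{-5/8}+\lambda^{-1/40}\big)E_i\leq E_i
\end{equation}
for $\lambda$ large. This completes the proof of \eqref{eq:ind}.

If the index $K$ is reached, then $R_K\leq L^{0.355}\lambda^{-\beta K}\leq\lambda L^{-0.005}<R_*$ for $N$ large. So in all cases the construction stops at an index $k$ with $R_k<R_*$. By \eqref{eq:ind}, the field $\ph_k$ has the required properties as soon as $L^{-0.045}\leq\ep$.

{\bf Calibration of constants.} The constants $C$ do not depend on $\lambda$, $N$ or $k$. We first choose $\lambda\geq7^4$ so that the last inequality in \eqref{eq:Ei} holds and $3\gamma+\log_\lambda7\leq10^{-4}$. This determines $R_*$. We then take $N$ large, depending on $\lambda$, $R_*$ and $\ep$. In particular $R_*$ does not depend on $\ep$.\qed

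\section{Localization at a corner}\label{sec:loc}

\begin{prop}\label{prop:corr}
There is a covariant field $\ph:\sZ^d\to\sR$, not necessarily bounded, such that almost surely $\ex(\ph)=0$ on every edge.
\end{prop}
\begin{proof}
Take fields given by proposition \ref{prop:red} with $\ep\to0$. Consider the laws of $(t,\sigma,\ph,\nabla\ph)$, where $\ph$ is viewed with values in $[-\infty,\infty]$ and $\nabla\ph$ with values in $\sR$. They are tight by \eqref{eq:grad}. Let $(t,\sigma,\tilde\ph,D)$ be a subsequential limit. It is stationary, $\sigma$ is still the same function of $t$, and $\tilde\ph(x+\ee_i)=\tilde\ph(x)+D_i(x)$. Moreover $\Prb(|\tilde\ph(0)|\leq R_*)\geq19/20$, and $t|v+D|=\sigma(v+D)$ by Fatou's lemma.

The event that $\tilde\ph$ is finite is translation invariant and has positive probability. We condition on it. The new law of $t$ is stationary and absolutely continuous with respect to the product law. By ergodicity it is the product law. We now have a real stationary field with $\ex(\tilde\ph)=0$.

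Set $\ph(x)=q_{1/2}(\tilde\ph(x)|t)$, which is covariant. On an edge, $\ex(\tilde\ph)=0$ means that $v+\nabla\tilde\ph$ is non-negative if $\sigma=t$, non-positive if $\sigma=-t$, and zero if $|\sigma|<t$. These are order relations determined by $t$, and conditional medians preserve them. So $\ex(\ph)=0$.
\end{proof}

In the rest of the paper, $\ph$ is this field and $u=v\cdot x+\ph$. By \eqref{eq:ex},
\begin{equation}\label{eq:calib}
j\,\nabla u=0\qquad\text{and}\qquad\sigma\,\nabla u=\sigma^\pm\,\nabla u=t\,|\nabla u|\qquad\text{on every edge.}
\end{equation}

\begin{proof}[Proof of theorem \ref{thm:loc}]
(i) As $\ph$ is stationary, $u$ is almost surely unbounded above and below. So $U=\{u>h\}$ and its complement are infinite. By \eqref{eq:calib}, $\sigma\nabla\ind_U=t|\nabla\ind_U|$. If $U'$ differs from $U$ at finitely many vertices, then
\[\sum_et\,\big(|\nabla\ind_{U'}|-|\nabla\ind_U|\big)\geq\sum_e\sigma\,\nabla(\ind_{U'}-\ind_U)=0\,.\]

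(ii) Write $V(f)=\sum_{B_n}t|\nabla f|$. Let $g=g_R(u_n-u)$ and $\Sigma=\sum_{\partial Q_n}|g|=\sum_{\partial Q_n}\min(|\ph|,R)$. On each edge, $\nabla(u+g)$ and $\nabla(u_n-g)$ are convex combinations of $\nabla u$ and $\nabla u_n$ with exchanged weights. Hence
\[V(u+g)+V(u_n-g)\leq V(u)+V(u_n)\,.\]
The minimality of $u_n$ gives $V(u_n-g)\geq V(u_n)-C\Sigma$, so $V(u+g)\leq V(u)+C\Sigma$. By \eqref{eq:calib}, \eqref{eq:ex} and \eqref{eq:ibp},
\[\sum_{B_n}|j|\,|\nabla g|\leq\sum_{B_n}\ex(\ph+g)=V(u+g)-V(u)-\sum_{B_n}\sigma\nabla g\leq C\Sigma\,.\]
Put $f=|g|/R$. Below, $x$ ranges over $\{0,\dots,n-1\}^d$. We have $\nabla_i(x_1f)(x)=\ind_{\{i=1\}}f(x)+(x+\ee_i)_1\nabla_if(x)$. Applying \eqref{eq:ibp} to the stream $j$ and the function $x_1f$, we get
\[\Big|\sum_xj_1(x)f(x)\Big|\leq Cn\Sigma/R\,.\]
Averaging over $r$ translates by $\ee_2$, as in lemma \ref{lem:flux}, gives
\[\E\Big|\sum_x(j_1(x)-w)f(x)\Big|\leq\omega(r)n^d+Cr\,\E\sum_x|\nabla_2f(x)|+Crn^{d-1}\,.\]
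Here $|\nabla_2f|\leq|\nabla_2u_n|/R+\min(|\nabla_2u|/R,1)$, and $\sum_x|\nabla_2u_n(x)|\leq Cn^d$. Altogether,
\[\limsup_{n\to\infty}\frac{|w|}{n^d}\sum_x\E f(x)\leq\omega(r)+C\,\E\min\Big(\frac{|\ph(0)|}R,1\Big)+Cr\Big(\frac1R+\E\min\Big(\frac{|\nabla_2u(0)|}R,1\Big)\Big)\,.\]
Letting $R\to\infty$ and then $r\to\infty$ shows that the left side tends to $0$ as $R\to\infty$. To conclude, note that $\Prb(|u_n(x)-v\cdot x|\geq2R)\leq\E f(x)+\Prb(|\ph(0)|\geq R)$.
\end{proof}

\section{Differentiability in dimension three}\label{sec:three}
We come to step 3 of the sketch. In this section $d=3$ and $G$ is not a Dirac mass. The constant field $\sigma^0_i=m\sgn(v_i)$ is a stream, so $\nu(v)\geq m\|v\|_1$ by lemma \ref{lem:dual}. We treat separately the cases of strict inequality and of equality. Constants may now depend on the parameters fixed in each proof.

\subsection{An Aizenman--Wehr bound}\label{sec:AW}
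Let $\Phi_h=F_n(\ind_{\{v\cdot x>h\}})$. An \emph{$L$-block} is a set of edges $y+B_L$ with $y\in L\sZ^3$; its vertices are those of $y+Q_L$. It is \emph{inner} if these vertices are in $Q_n$ at distance at least $\sqrt n$ from $\partial Q_n$. The next two statements do not use the corner.

\begin{prop}\label{prop:AW}
Fix an integer $L_0$ and $R,\eta>0$. For $n$ large enough and all $h\in\sR$, there are fewer than $\eta n^2$ inner $L_0$-blocks $B$ that have a vertex with $|v\cdot x-h|\leq R$ and satisfy $\|\pi_B\Phi_h\|_2\geq\eta$.
\end{prop}

\begin{lem}\label{lem:shift}
Let $B$ be any translate of $B_L$ lying in $Q_n$ at distance at least $L+10$ from $\partial Q_n$, and let $y\in\{\pm\ee_1,\pm\ee_2,\pm\ee_3\}$. For all $\xi\in[m,M]^B$,
\[\big|\E[\Phi_h\,|\,t_B=\xi]-\E[\Phi_h\,|\,t_{B+y}=\xi(\cdot-y)]\big|\leq CL\,.\]
\end{lem}
\begin{proof}
Let $K_r$ be the cube of vertices at $\ell^\infty$ distance at most $r$ from the vertices of $B$. Let $t$ be equal to $\xi$ on $B$ and i.i.d.\ elsewhere. For $1\leq r\leq L$, define $t^r(e+y)=t(e)$ if $e$ has both endpoints in $K_r$, and $t^r(e)=t(e)$ if $e$ has no endpoint in $K_{r+1}$. Give the other edges new independent capacities. Then $t^r$ equals $\xi(\cdot-y)$ on $B+y$ and is i.i.d.\ elsewhere.

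Let $f$ be an optimal indicator for $\Phi_h(t)$. In the environment $t^r$, use the competitor equal to $f(\cdot-y)$ on $K_r+y$ and to $f$ elsewhere. This gives $\Phi_h(t^r)\leq\Phi_h(t)+CN_r$, where $N_r$ is the number of edges with $\nabla f\neq0$ within distance $3$ of the boundary of $K_r$. Comparing $f$ with $f\ind_{K_{L+5}^c}$ shows that at most $CL^2$ edges of $K_{L+5}$ have $\nabla f\neq0$. So $\sum_rN_r\leq CL^2$. Averaging over $r$ and taking means gives one inequality. The other follows by exchanging $B$ and $B+y$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:AW}]
Suppose that for arbitrarily large $n$ there are $h$ and a family $\fB$ of at least $\eta n^2$ such blocks. Write $\Phi=\Phi_h$. A minimal cutset has at most $Cn^2$ edges, so $\Var\Phi\leq Cn^2$ by the Efron--Stein inequality.

Fix $y_0\in L_0\sZ^3$ with $v\cdot y_0>2R+4L_0$. The families $\fB+iy_0$, $i\geq0$, are disjoint. By \eqref{eq:orth}, for some $y=iy_0$ with $i\leq C$,
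\[\sum_{B\in\fB}\|\pi_{B+y}\Phi\|_2^2\leq\tfrac14\eta^3n^2\,,\qquad\text{whereas}\qquad\sum_{B\in\fB}\|\pi_B\Phi\|_2^2\geq\eta^3n^2\,.\]
Thus $D=\Phi(t)-\Phi(t(\cdot-y))$ satisfies $\Var D\leq Cn^2$ and $\sum_{B\in\fB}\|\pi_BD\|_2^2\geq\eta^3n^2/4$.

Let $k\geq2$ be an integer, and let $n$ be large depending on $k$. The constants below do not depend on $k$. Let $\mathcal V(L)$ be the sum of $\|\pi_BD\|_2^2$ over all $L$-blocks. By \eqref{eq:orth}, $\mathcal V(L)\leq\mathcal V(kL)\leq Cn^2$. So there is $L=L_0k^i$, with $0\leq i<k$, such that $\mathcal V(kL)-\mathcal V(L)\leq Cn^2/k$. For a $kL$-block $B'$, let $X_{B'}$ be the sum of $\pi_BD$ over the $L$-blocks $B\subset B'$. Let $\fB'$ be the set of $kL$-blocks that contain a block of $\fB$. They all lie near one plane, so there are at most $Cn^2/(kL)^2$ of them. By \eqref{eq:orth},
\[\sum_{B'\in\fB'}\|X_{B'}\|_2^2\geq cn^2\qquad\text{and}\qquad\sum_{B'\in\fB'}\|\pi_{B'}D-X_{B'}\|_2^2\leq Cn^2/k\,.\]
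Hence some $B'\in\fB'$ satisfies
\begin{equation}\label{eq:goodblock}
\|X_{B'}\|_2^2\geq c(kL)^2+ck\,\|\pi_{B'}D-X_{B'}\|_2^2\,.
\end{equation}
Applying lemma \ref{lem:shift} $\|y\|_1$ times, we get $|\pi_{B'}D|\leq CkL$, and $|\pi_BD|\leq CL$ for each $L$-block $B\subset B'$. Also $\|X_{B'}\|_2\leq\|\pi_{B'}D\|_2$.

Therefore $Z_k=X_{B'}/(kL)$ is a sum of independent centered variables bounded by $C/k$, and its variance is in $[c,C]$. By Lindeberg's theorem, a subsequence of $(Z_k)$ converges in law to a non-degenerate Gaussian variable. But by \eqref{eq:goodblock}, $Z_k$ is at $L^2$ distance at most $Ck^{-1/2}$ from $\pi_{B'}D/(kL)$, which is bounded by $C$. This is a contradiction.
\end{proof}

\subsection{The case $\nu(v)>m\|v\|_1$}

\begin{prop}\label{prop:case1}
If $\nu(v)>m\|v\|_1$, then $v$ is not a corner.
\end{prop}
\begin{proof}
Suppose that it is, and let $\ep>0$. Put $\psi=u_n-v\cdot x$. By theorem \ref{thm:loc} (ii) there is $R\geq1$ such that, for $n$ large, the mean number of vertices with $|\psi|\geq R$ is at most $\ep n^3$. In steps 1 and 2, the constants $C$ do not depend on $\ep$, $R$ or $L_0$.

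{\bf Step 1. Most of the capacity lies near the hyperplanes.} For $e\in B_n$ with base $x$, let $a(e)$ be the Lebesgue measure of the set of $h$ such that $|h-v\cdot x|\leq R+1$ and $e$ is in the edge boundary of $\{u_n>h\}$. Let $b(e)=|\nabla u_n(e)|-a(e)$. Put
\[u'=v\cdot x+g_R(\psi)\qquad\text{and}\qquad u''=u_n-g_{R+2}(\psi)\,.\]
By linear interpolation along $e$,
\[|\nabla u'(e)|\leq a(e)+\ind_{\{|\psi|\geq R\text{ at an endpoint of }e\}}\,,\qquad|\nabla u''(e)|\leq|v(e)|+b(e)\,.\]
Since $u'=v\cdot x$ on $\partial Q_n$, \eqref{eq:ibp} gives $\E\sum_{B_n}t|\nabla u'|\geq\E\sum_{B_n}\sigma\nabla u'=\nu(v)n^3$. The proof of proposition \ref{prop:start} shows that $\E\sum_{B_n}t|\nabla u_n|=(\nu(v)+o(1))n^3$. So, for $n$ large,
\begin{equation}\label{eq:ab}
\E\sum_{B_n}t\,a\geq(\nu(v)-C\ep)n^3\qquad\text{and}\qquad\E\sum_{B_n}t\,b\leq C\ep n^3\,.
\end{equation}

{\bf Step 2. Lowering the capacities in a block.} Let $B$ be an inner $L_0$-block. Let $\Delta_{B,h}\in[0,3ML_0^3]$ be the decrease of $\Phi_h$ when all capacities in $B$ are set to $m$. Let $u^B$ be equal to $u''$ at the interior vertices of $B$ and to $u_n$ elsewhere. For almost every $h$, the function $\ind_{\{u_n>h\}}$ is optimal for $\Phi_h$ and $\ind_{\{u^B>h\}}$ is a competitor. Hence
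\[\Delta_{B,h}\geq\sum_B\big(t\,|\nabla\ind_{\{u_n>h\}}|-m\,|\nabla\ind_{\{u^B>h\}}|\big)\,.\]
Let $H_B$ be the set of $h$ such that $|h-v\cdot x|\leq R+1$ for some vertex $x$ of $B$. As $|u''-u_n|\leq R+2$,
\[\int_{H_B}\Delta_{B,h}\,dh\geq\sum_B\big(t\,a-m|\nabla u^B|\big)\geq\sum_B(t\,a-m\,b)-m\|v\|_1L_0^3-CRL_0^2\,.\]
We sum over the inner blocks. They cover all but $o(n^3)$ edges, and $a\leq2R+2$. By \eqref{eq:ab},
\[\sum_B\int_{H_B}\E\Delta_{B,h}\,dh\geq\big(\nu(v)-m\|v\|_1-C\ep-CR/L_0-o(1)\big)n^3\,.\]
We choose $\ep$ small and then $L_0$ large, so that the right side is at least $cn^3$.

{\bf Step 3. Conclusion.} All the sets $H_B$ lie in an interval of length $Cn$, and each $h$ belongs to at most $Cn^2$ of them. As $\Delta_{B,h}$ is bounded, there are $c_1>0$ and, for $n$ large, a level $h$ and at least $c_1n^2$ inner blocks with $h\in H_B$ and $\E\Delta_{B,h}\geq c_1$. For such a block, $\pi_B\Phi_h$ is a function of $t_B$ that is $1$-Lipschitz for the $\ell^1$ norm. Its value at $t_B\equiv m$ is $-\E\Delta_{B,h}\leq-c_1$. So it is at most $-c_1/2$ when all capacities in $B$ are below $m+c_1/(6L_0^3)$. This event has a fixed positive probability, since $m$ is in the support of $G$. Thus $\|\pi_B\Phi_h\|_2\geq c$, which contradicts proposition \ref{prop:AW}.
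\end{proof}

\subsection{The case $\nu(v)=m\|v\|_1$}
Here we perturb of order $\ell^2$ capacities, each with probability $1/\ell$. Perturbations of this size, whose density is bounded in $L^2$, are a standard tool for fluctuation bounds, see \cite{Cha}.

\begin{prop}\label{prop:case2}
If $\nu(v)=m\|v\|_1$, then $v$ is not a corner.
\end{prop}
\begin{proof}
Suppose that it is. We may take $\sigma^-=\sigma^0$ in section \ref{sec:corner}. Then \eqref{eq:calib} gives $\sigma^0\nabla u=t|\nabla u|$. In particular $\nabla u=0$ on the edges with $t>m$.

{\bf Step 1. Flow lines of $j$.} For neighbours $x,y$, let $j(x\to y)\geq0$ be the positive part of the amount that $j$ sends from $x$ to $y$. By the node law, $\mu(x):=\sum_yj(x\to y)=\sum_yj(y\to x)$. If $\mu(x)>0$, let $(X_k)_{k\in\sZ}$ be, under $\bP_x$, the two-sided Markov chain with $X_0=x$ and transitions
\[\bP_x(X_1=y)=\frac{j(x\to y)}{\mu(x)}\,,\qquad\bP_x(X_{-1}=y)=\frac{j(y\to x)}{\mu(x)}\,.\]
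The measure $\mu$ is invariant in both time directions. By \eqref{eq:calib}, $u$ is constant along the chain. Under the finite measure $\mu(0)\,\Prb\otimes\bP_0$, the sequence $(t(\cdot+X_k),X_{k+1}-X_k)_k$ is stationary, and the integral of $X_1$ is $\E j\neq0$. By Birkhoff's theorem, $X_k/k$ has a non-zero limit on a set of positive measure. So $0$ is transient with positive probability.

Let $\Gamma(x)$ be the mean number of visits to $x$ at times $k\geq0$ under $\bP_x$. It is the same for times $k\leq0$. Put $\mu^\circ(x)=\mu(x)\ind_{\{\Gamma(x)<\infty\}}$, so that $\E\mu^\circ(0)>0$. By mixing, there are $A_0$ and $x_0\in\sZ^3$ with $v\cdot x_0>2A_0+2$ such that
\[\alpha(z)=\min\big(\mu^\circ(z),\mu^\circ(z+x_0)\big)\,\ind_{\{|\ph(z)|\leq A_0,\ |\ph(z+x_0)|\leq A_0\}}\]
has a positive mean $\bar\alpha$. If $\alpha(z)>0$, then $u(z+x_0)>u(z)+2$.

Call $y$ \emph{tame} if $\mu(y)>0$, $\Gamma(y)\leq A$ and $|\ph(y)|\leq A$. A recurrent site leads only to recurrent sites. So the stationary sequence $\ind_{\{\Gamma(X_k)<\infty\}}$ is monotone, hence constant. We can therefore fix $A$ such that, for all $k\in\sZ$,
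\begin{equation}\label{eq:tame}
\E\big[\mu^\circ(0)\bP_0(X_k\text{ is not tame})\big]=\E\big[\mu^\circ(0)\ind_{\{0\text{ is not tame}\}}\big]\leq\bar\alpha/4\,.
\end{equation}

{\bf Step 2. The perturbation.} Fix a lattice path $\gamma$ from $0$ to $x_0$. For $\ell$ large, choose a set $\mathcal S$ of at least $c\ell^2$ vertices in $\{|v\cdot z|\leq1,\ \|z\|_2\leq\ell\}$ such that the paths $z+\gamma$, $z\in\mathcal S$, are disjoint. It has at most $C\ell^2$ elements. Let $(\xi_z)_{z\in\mathcal S}$ be independent Bernoulli variables of parameter $1/\ell$, independent of $t$. Whenever $\xi_z=1$, resample the capacities of $z+\gamma$ according to $G$ conditioned on $]m,M]$. Call $\tilde t$ the resulting environment, and let $\tilde u$ be the function $u$ in the environment $\tilde t$.

The law of $\tilde t$ has a density with respect to that of $t$, whose second moment is at most $(1+C\ell^{-2})^{C\ell^2}\leq C$. Let $\mathcal Z=\{y:|\tilde u(y)-u(y)|>1\}$. We claim that
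\begin{equation}\label{eq:Z}
\lim_{\ell\to\infty}\sup_y\Prb(y\in\mathcal Z)=0\,.
\end{equation}
Given $\ep>0$, approximate $\ph(0)$ within $1/2$, outside an event of probability $\ep$, by a function of finitely many capacities. Translate this approximation to $y$. By the Cauchy--Schwarz inequality, it fails for $\tilde t$ with probability at most $C\sqrt\ep$. The environments $t$ and $\tilde t$ agree on these finitely many edges with probability $1-O(1/\ell)$. This proves \eqref{eq:Z}.

{\bf Step 3. Each modified path changes $u$ along a flow line.} Almost surely $\sigma^0\nabla\tilde u=\tilde t\,|\nabla\tilde u|$. If $\nabla\tilde u(e)\neq0$, then $\tilde t(e)=m$, so $t(e)=m$. Thus $\sigma^0\nabla\tilde u=t|\nabla\tilde u|$. With $j$ and $\sigma^+$ taken in the environment $t$, we get
\[2j\,\nabla\tilde u=\sigma^+\nabla\tilde u-t\,|\nabla\tilde u|\leq0\,.\]
So $\tilde u$ is non-increasing along the chain.

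Suppose that $\xi_z=1$ and $\alpha(z)>0$. Then $\tilde u$ is constant on $z+\gamma$. Let $y^-$ be reached by the backward chain from $z$, and $y^+$ by the forward chain from $z+x_0$. We have $\tilde u(y^+)\leq\tilde u(y^-)$, whereas $u(y^+)>u(y^-)+2$. So $y^-$ or $y^+$ is in $\mathcal Z$. It follows that, for all $k\geq1$,
\begin{equation}\label{eq:dich}
\bP_z(X_{-k}\in\mathcal Z)+\bP_{z+x_0}(X_k\in\mathcal Z)\geq1\,.
\end{equation}
Define $\mathcal N(y)=\sum_{z\in\mathcal S}\xi_z\,n_z(y)$, where
\[n_z(y)=\ind_{\{y\text{ is tame}\}}\,\alpha(z)\sum_{k=1}^\ell\big(\bP_z(X_{-k}=y)+\bP_{z+x_0}(X_k=y)\big)\]
depends only on $t$. By \eqref{eq:dich} and \eqref{eq:tame},
\[\sum_y\E\big[\mathcal N(y)\ind_{\{y\in\mathcal Z\}}\big]\geq\mathrm{card}(\mathcal S)\,\bar\alpha/2\geq c\ell^2\,.\]
On the other hand, $n_z(y)\leq C$, because $\Gamma(y)\leq A$ for tame $y$. By invariance of $\mu$, $\sum_zn_z(y)\leq2\ell\mu(y)\leq C\ell$. Hence $\E\,\mathcal N(y)^2\leq C$. Finally, $u$ is constant along the chain, so $\mathcal N(y)=0$ unless $|v\cdot y|\leq C$ and $\|y\|_2\leq2\ell+C$. There are at most $C\ell^2$ such points. The Cauchy--Schwarz inequality gives $c\leq C\sup_y\Prb(y\in\mathcal Z)^{1/2}$, which contradicts \eqref{eq:Z}.
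\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
By propositions \ref{prop:case1} and \ref{prop:case2}, no unit vector is a corner. So $\nu$ is differentiable on $\sR^3\setminus\{0\}$, and being convex it is of class $\mathcal C^1$ there. Every supporting plane of $\cW$ meets $\cW$ at a single point, which means that $\cW$ is strictly convex.
\end{proof}

\end{document}
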